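\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\len}{\operatorname{len}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Shortest Disjoint Cycles in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In min-sum cycle packing the goal is to find $k$ vertex-disjoint cycles of minimum total length. We give a deterministic polynomial-time algorithm for every fixed $k$ in directed graphs with unit or polynomially bounded integer lengths. The algorithm also counts the optimal solutions, and it can minimize the longest cycle instead of the sum. For arbitrary lengths it yields a fully polynomial-time approximation scheme. The same method counts the systems of $k$ disjoint shortest paths between given terminals of an arbitrary positively weighted directed graph in $n^{O(k\log k)}$ time.
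\end{abstract}

\section{Introduction}
Disjoint paths and disjoint cycles behave very differently in directed graphs. Linking two given pairs of terminals by disjoint paths is NP-hard~\cite{FHW}. In contrast, Reed, Robertson, Seymour and Thomas~\cite{RRST} showed in 1996 that $k$ disjoint cycles can be found in polynomial time for every fixed $k$. Their algorithm gives no control over the lengths of the cycles. This paper concerns the optimization problem, in which the $k$ cycles should be as short as possible.

For $k=1$ this is the problem of computing the girth. For larger $k$ the cycles compete for vertices, and an optimal solution may have to run along routes that are far from shortest. To the best of our knowledge, no polynomial-time algorithm was known for any $k\ge3$, even with unit lengths. We obtain one by counting solutions instead of searching for them. Counting allows us to include systems of walks that collide, and to subtract them later.

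A \emph{packing} is a set of $k$ vertex-disjoint directed cycles, and $\OPT$ is the least total length of a packing ($\infty$ if there is none). We treat $k\ge2$ as fixed. Multiplicative constants in running times may depend on $k$, while constants hidden in exponents are absolute. All our algorithms are deterministic.

\subsection{Related work}

\paragraph{Packing directed cycles.}
Reed et al.~\cite{RRST} proved Younger's conjecture: there is a number $F=F(k)$ such that a directed graph with no packing can be made acyclic by deleting fewer than $F$ vertices. Their algorithm is based on this theorem. The case $k=2$ is due to McCuaig~\cite{McCuaig}. By a result of Slivkins~\cite{Slivkins}, deciding whether a packing exists is W[1]-hard, so the exponent of the running time is expected to grow with $k$.

\paragraph{Packing short cycles.}
The closest earlier result is due to Bentert et al.~\cite{Packing}, who solved min-sum cycle packing for every fixed $k$ in weighted \emph{undirected} graphs. In directed graphs with small lengths, a randomized algorithm for $k=2$ can be extracted from the permanent-modulo-4 method of Bj\"orklund, Husfeldt and Kaski~\cite{BH,BHK}. Indeed, for a weighted adjacency matrix $\mathbf A$, the sum $\operatorname{per}(\mathbf I+\mathbf A)+\det(\mathbf I-\mathbf A)$ is twice the generating function of the families of an even number of disjoint cycles. This identity only sees the parity of the number of cycles, so it does not separate three cycles from one.

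\paragraph{Disjoint shortest paths.}
Eilam-Tzoreff~\cite{ET} asked whether one can decide in polynomial time, for fixed $k$, if $k$ terminal pairs can be linked by disjoint paths, each of which is a shortest path. B\'erczi and Kobayashi~\cite{BK} solved the directed case for $k=2$, and Lochet~\cite{Lochet} solved the undirected case for all $k$. The directed case for all $k$ was settled very recently by Cao, Qi and Wang~\cite{CQW}, by Amiri~\cite{Amiri}, and by Lochet, Ramanujan and Saurabh~\cite{LRS}. The last two papers obtain time $n^{O(k^2)}$, and~\cite{LRS}, which uses guillotine cuts, sketches an improvement to $n^{O(k\log k)}$.

We are not aware of a polynomial-time algorithm that \emph{counts} the solutions for $k\ge3$. For $k=2$, Akmal, Vassilevska Williams and Wein~\cite{AVW} (in undirected and acyclic graphs) and Choudhary, Kumar and Saggi~\cite{CKS} (in directed graphs) evaluate their generating polynomial in characteristic two. The latter paper also finds two shortest paths with as few common vertices as possible, and poses this problem for $k\ge3$ as open.

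\paragraph{Counting by subtraction.}
Our starting point is the way in which Bar-Natan, Charalampopoulos, Gawrychowski, Mozes and Weimann~\cite[Section~4]{BCGMW} count shortest paths that avoid failed vertices. They cut every unwanted path at its \emph{first} failed vertex. This represents it exactly once as a pair of independently chosen parts, and the desired count follows by subtraction. The algorithms of~\cite{AVW,CKS} similarly classify pairs of paths by their first intersection.

We use several other known tools. Expressing injectivity as a weighted sum over identifications is the classical relation between subgraph counts and homomorphism counts; see Curticapean, Dell and Marx~\cite{CDM}. Our cuts come from the directed region growing of Leighton and Rao~\cite{LR}, which we encode in a single real function, in the spirit of embeddings into the line~\cite{Rabinovich}. Letting a boundary grow until it can be split is the scheme of Robertson and Seymour for approximating treewidth~\cite{RS}.

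\subsection{Our results}
\begin{itemize}
\item Section~\ref{sec:count} contains our main tool. It counts $k$-tuples of disjoint paths within any family of walks that is described by acyclic graphs and in which every subwalk from $u$ to $v$ has length $O(d(u,v)+g)$. Here $d$ denotes distance and $g$ is at most the girth.

\item Section~\ref{sec:cycles} solves min-sum cycle packing in directed graphs with lengths in $\{1,\dots,W\}$ in $n^{O(k^5F^2\log F)}W^{O(1)}$ time, and counts the optimal packings. The min-max problem is solved with $W^{O(k)}$ in place of $W^{O(1)}$. For arbitrary lengths, both objectives can be approximated within $1+\epsilon$ in time polynomial in the input size and $1/\epsilon$.

\item Section~\ref{sec:dsp} counts $k$ disjoint shortest paths in directed graphs with arbitrary positive lengths in $n^{O(k\log k)}$ time. This matches the bound sketched in~\cite{LRS} for deciding whether a solution exists. In the same time we minimize the number of shared vertices, which answers the question of~\cite{CKS}.
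\end{itemize}

There are two new steps. The first is to run the subtraction of Bar-Natan et al.\ on the \emph{first minimum cut} of a system of colliding walks, in place of the first failed vertex of one path. The second is a rounding lemma for fractional packings of short cycles. By duality it supplies new edge lengths under which every near-optimal packing is only a constant factor longer than the girth.

We do not know whether min-sum cycle packing can be solved exactly in polynomial time when the lengths are exponentially large. For the min-max objective this is NP-hard already for $k=2$; see the end of Section~\ref{sec:cycles}. Note also that the bound on $F$ in~\cite{RRST} grows very quickly. We use it as a black box, so any better bound improves our exponent.

\section{Preliminaries}\label{sec:prelim}
The input is a directed graph $G$ with $n$ vertices and positive rational edge lengths $\len(\cdot)$. It has no loops or parallel edges, but it may have cycles with two edges. Paths and cycles are directed and simple, while walks may repeat vertices. We write $d(u,v)$ for the distance from $u$ to $v$, and we count arithmetic operations on lengths at unit cost. Logarithms are binary.

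\paragraph{Cycles, flows and linear programs.}
We rely on the following theorem.

\begin{theorem}[\cite{RRST}]\label{thm:rrst}
For every $k$ there is an integer $F=F(k)$ such that every directed graph has either $k$ vertex-disjoint cycles or a set of fewer than $F$ vertices that meets all cycles.
\end{theorem}

A union of $k-1$ disjoint cycles shows that $F\ge k$. We also use three standard facts~\cite{Schrijver}. The first is linear programming duality. The second is that a network with integer capacities has an integral minimum-cost flow of any feasible integer value. The third is that the ellipsoid method finds a point of a rational polytope, or reports that it is empty, in polynomial time, given a polynomial-time separation procedure and inequalities of polynomial bit size.

\paragraph{Tracks.}
Let $g\ge0$ be a number such that every cycle of $G$ has length at least $g$. We replace all infinite distances by a single number that exceeds $g$ and all finite distances. The triangle inequality still holds, and for $u\ne v$ we have $d(u,v)>0$ and $d(u,v)+d(v,u)\ge g$.

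A \emph{track} is an acyclic directed graph $D$ without parallel arcs in which every node $x$ has a \emph{location} $\bar x\in V(G)$, such that $\bar x\bar y$ is an edge of $G$ for every arc $xy$. We reserve the words node and arc for tracks. Each path of $D$ projects to a walk in $G$. For an integer $\Lambda\ge1$, the track is \emph{$\Lambda$-taut} if every path of $D$, say from $x$ to $y$, projects to a walk of length at most
\begin{equation}\label{eq:taut}
\Lambda\,\bigl(d(\bar x,\bar y)+g\bigr).
\end{equation}
Such a walk visits each vertex at most $2\Lambda$ times. To see this, suppose that it returns $q\ge1$ times to some vertex. The subwalk between the first and the last visit has positive length, which is at least $qg$ and at most $\Lambda g$. Hence $g>0$ and $q\le\Lambda$.

\section{Counting Disjoint Paths in Taut Tracks}\label{sec:count}
We are given node-disjoint $\Lambda$-taut tracks $D_1,\dots,D_k$ with $N$ nodes in total, and nodes $s_i,t_i\in D_i$. Put $K=2\Lambda k$. Every arc $e$ has a weight $w(e)$ in a commutative ring, and we are also given ring elements $\varphi(0)=1,\varphi(1),\dots,\varphi(K)$. The task is to compute
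\begin{equation}\label{eq:goal}
Z^*=\sum_{(P_1,\dots,P_k)}\ \prod_{i=1}^k\prod_{e\in P_i}w(e)\ \prod_{v\in V(G)}\varphi(q_v),
\end{equation}
where $P_i$ ranges over the $s_i$-to-$t_i$ paths of $D_i$, and $q_v$ is the number of nodes of $P_1\cup\dots\cup P_k$ located at $v$. The main case is $\varphi(1)=1$ and $\varphi(q)=0$ for $q\ge2$. Then a tuple contributes only if it projects to $k$ disjoint simple paths. We assume that each $t_i$ is reachable from $s_i$, since otherwise $Z^*=0$.

\paragraph{Warm-up.}
Let us recall the recurrence of~\cite{BCGMW}. Sort the failed vertices $v_1,v_2,\dots$ by their distance from a source $s$. Let $\mathit{paths}(u,v)$ be the number of shortest $u$-to-$v$ paths, and let $R[j]$ count the shortest $s$-to-$v_j$ paths with no earlier failed vertex. Cutting at the first failed vertex gives
\[
\mathit{paths}(s,v_j)=R[j]+\sum_i R[i]\cdot \mathit{paths}(v_i,v_j),
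\]
where $i<j$ ranges over the failed vertices on shortest $s$-to-$v_j$ paths. The condition that defines $R[j]$ is never tested. Its count is whatever remains after the other terms are subtracted.

For disjoint paths, a vertex used by one path acts as a failed vertex for the others. Accounting for the collisions at that vertex cuts the paths into more segments, and if we keep doing so the number of subproblems becomes exponential. We will show that a system with many segments always has a small cut, even when its walks collide. It may have many such cuts. To count it once, we cut at the first minimum cut, and we enforce the condition of being first by subtraction.

\paragraph{Frames and configurations.}
Write $x\preceq y$ if node $y$ is reachable from node $x$, and $x\prec y$ if moreover $x\neq y$. A \emph{segment} is a pair $(a,b)$ with $a\preceq b$. It has two \emph{ends}, one at $a$ and one at $b$, which we regard as distinct even if $a=b$. A \emph{frame} is a set $\Sigma$ of segments such that those in any one track can be listed as $(a_1,b_1),(a_2,b_2),\dots$ with $b_j\prec a_{j+1}$ for all $j$.

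A \emph{realization} of $\Sigma$ chooses an $a$-to-$b$ path for every segment $(a,b)$. By acyclicity, the paths chosen in $D_i$ are disjoint subpaths of a single path of $D_i$. In particular, at most $K$ nodes of a realization share a location. We weight a realization as in~\eqref{eq:goal}, and let $Z(\Sigma)$ be the total weight of the realizations of $\Sigma$. Thus $Z(\emptyset)=1$ and $Z^*=Z(\{(s_1,t_1),\dots,(s_k,t_k)\})$.

Define $\kappa(1),\dots,\kappa(K)$ by
\[
\kappa(q)=\varphi(q)-\sum_{j=1}^{q-1}\binom{q-1}{j-1}\kappa(j)\,\varphi(q-j).
\]
Then $\varphi(q)$ is the sum, over all partitions $\pi$ of a $q$-element set, of $\prod_{\beta\in\pi}\kappa(|\beta|)$. This follows by induction, by considering the part that contains a fixed element.

A \emph{configuration} of $\Sigma$ is a realization together with a partition of its nodes into \emph{blocks}, where the nodes of each block have the same location. Different blocks may also share a location. The weight of a configuration is the product of its arc weights and of $\kappa(|\beta|)$ over its blocks $\beta$. Expanding each factor $\varphi(q_v)$ shows that
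\[
Z(\Sigma)\text{ is the total weight of the configurations of }\Sigma.
\]
A union of blocks is called a \emph{closed} set.

\paragraph{Splits.}
A \emph{split} $\sigma$ of $\Sigma$ replaces each segment $(a,b)$ by segments $(a_1,b_1),\dots,(a_q,b_q)$, where $q\ge1$, $a_1=a$, $b_q=b$, and each $b_ja_{j+1}$ is an arc, called a \emph{cut arc}. It assigns these segments alternately to two sets $\Sigma_1$ and $\Sigma_2$, starting with either one. Both sets are frames, and together with $\Sigma$ they determine $\sigma$. The split is \emph{proper} if both are nonempty. Let $w(\sigma)$ be the product of the weights of the cut arcs. Every end of $\Sigma$ is \emph{inherited} by $\Sigma_1$ or by $\Sigma_2$, and every cut arc creates one \emph{new} end in each of them.

Take a configuration of $\Sigma$ and a closed set $X$. The maximal subpaths inside $X$ and outside $X$ define a split, a configuration of $\Sigma_1$ on $X$, and a configuration of $\Sigma_2$ on the other nodes. Conversely, given a split, \emph{any} configuration of $\Sigma_1$ and \emph{any} configuration of $\Sigma_2$ can be joined along the cut arcs. We therefore have a bijection
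\begin{equation}\label{eq:bij}
(\text{configuration }\Gamma\text{ of }\Sigma,\ \text{closed set }X)\ \longleftrightarrow\ (\text{split }\sigma,\ \Gamma_1,\ \Gamma_2),
\end{equation}
where $\Gamma_j$ is a configuration of $\Sigma_j$. The weight of $\Gamma$ is $w(\sigma)$ times the weights of $\Gamma_1$ and $\Gamma_2$.

\paragraph{The first cut.}
A \emph{marking} $\lambda$ of $\Sigma$ declares each end \emph{left} or \emph{right}. Let $n_L$ and $n_R$ be the numbers of left and right ends, and put $\mu(\lambda)=\min(n_L,n_R)$. The \emph{cost} of a closed set $X$ in a configuration is
\begin{align*}
c(X)={}&\#\{\text{arcs of the realization with exactly one endpoint in }X\}\\
&+\#\{\text{left ends outside }X\}+\#\{\text{right ends inside }X\}.
\end{align*}
This number depends only on $\lambda$ and on the corresponding split, so we also call it the cost of that split. The empty set costs $n_L$ and the set of all nodes costs $n_R$.

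Checking each arc and each end separately gives $c(X\cap Y)+c(X\cup Y)\le c(X)+c(Y)$. Hence the intersection of two closed sets of minimum cost has minimum cost. The intersection of all of them is the \emph{first cut} of the configuration. Its cost is at most $\mu(\lambda)$.

A split induces markings $\lambda_1$ of $\Sigma_1$ and $\lambda_2$ of $\Sigma_2$. Inherited ends keep their marks, the new ends of $\Sigma_1$ are right, and the new ends of $\Sigma_2$ are left. The next lemma says that being the first cut is a separate condition on each side.

\begin{lemma}\label{lem:first}
In~\eqref{eq:bij}, $X$ is the first cut of $\Gamma$ if and only if the first cut of $\Gamma_1$ under $\lambda_1$ consists of all its nodes and the first cut of $\Gamma_2$ under $\lambda_2$ is empty.
\end{lemma}
\begin{proof}
Let $c_1$ and $c_2$ be the cost functions of $\Gamma_1$ and $\Gamma_2$. For a closed $Y\subseteq X$, a cut arc contributes to $c(Y)$ exactly when its new right end lies in $Y$. For a closed $Y'$ disjoint from $X$, a cut arc contributes to $c(X\cup Y')$ exactly when its new left end lies outside $Y'$. Therefore
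\begin{align*}
c(Y)&=c_1(Y)+\#\{\text{left ends inherited by }\Sigma_2\},\\
c(X\cup Y')&=c_2(Y')+\#\{\text{right ends inherited by }\Sigma_1\}.
\end{align*}
So the two conditions state that every closed proper subset of $X$ costs more than $X$, and that every closed superset of $X$ costs at least as much as $X$. Both hold when $X$ is the first cut. Conversely, if they hold, then every closed set $Y$ satisfies
\[
c(Y)\ \ge\ c(Y\cap X)+c(Y\cup X)-c(X)\ \ge\ c(Y\cap X)\ \ge\ c(X),
\]
and the last inequality is strict unless $X\subseteq Y$.
\end{proof}

\paragraph{The recurrences.}
Let $\Sigma$ be nonempty. Let $A(\Sigma,\lambda)$ be the total weight of the configurations whose first cut consists of all nodes, and let $B(\Sigma,\lambda)$ be the total weight of those whose first cut is empty. Define
\begin{equation}\label{eq:S}
S(\Sigma,\lambda)=\sum_{\substack{\text{proper splits }\sigma\\ \text{of cost at most }\mu(\lambda)}} w(\sigma)\,A(\Sigma_1,\lambda_1)\,B(\Sigma_2,\lambda_2).
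\end{equation}
By~\eqref{eq:bij} and Lemma~\ref{lem:first}, this sum counts each of the remaining configurations exactly once, at its first cut. Thus
\begin{equation}\label{eq:main}
Z(\Sigma)=A(\Sigma,\lambda)+B(\Sigma,\lambda)+S(\Sigma,\lambda).
\end{equation}
If $n_L\le n_R$, then the set of all nodes is never the first cut. If $n_L>n_R$, then the empty set is never the first cut. So one of the two unknowns vanishes, and we get the other by subtraction:
\begin{equation}\label{eq:AB}
\bigl(A(\Sigma,\lambda),\,B(\Sigma,\lambda)\bigr)=
\begin{cases}
\bigl(0,\ Z(\Sigma)-S(\Sigma,\lambda)\bigr)&\text{if }n_L\le n_R,\\
\bigl(Z(\Sigma)-S(\Sigma,\lambda),\ 0\bigr)&\text{if }n_L>n_R.
\end{cases}
\end{equation}
The frames in~\eqref{eq:S} have no more segments than $\Sigma$. Indeed, each end of $\Sigma_1$ is an inherited left end, an inherited right end, or a new end. The ends of the last two kinds are paid for by the cost of $\sigma$. Hence $\Sigma_1$ has at most $n_L+\mu(\lambda)\le n_L+n_R$ ends, and the argument for $\Sigma_2$ is symmetric.

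It remains to compute $Z(\Sigma)$ itself, and we have two ways to do so. For the first, fix a node $p$ at which a segment of $\Sigma$ starts, and apply~\eqref{eq:bij} with $X$ equal to the block of $p$. Since $G$ has no loops, no arc joins two nodes of $X$. We obtain
\begin{equation}\label{eq:peel}
Z(\Sigma)=\sum_\sigma w(\sigma)\,\kappa(|\Sigma_1|)\,Z(\Sigma_2),
\end{equation}
where $\sigma$ ranges over the splits in which $\Sigma_1$ contains $(p,p)$ and consists only of segments $(x,x)$ with $\bar x=\bar p$. Here $|\Sigma_1|\le K$, and so $|\Sigma_2|\le|\Sigma|+K$.

The second way is for frames that have grown too large. Call a marking \emph{good} if every configuration has a closed set of cost less than $\mu(\lambda)$. For a good marking both $A$ and $B$ vanish, so $Z(\Sigma)=S(\Sigma,\lambda)$.

\paragraph{Finding a good marking.}
We first construct a function that separates many ends from one another and changes little along every path of a track. The \emph{variation} of $h\colon V(G)\to[0,1]$ along such a path is the sum of $|h(\bar x)-h(\bar y)|$ over its arcs $xy$.

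\begin{lemma}\label{lem:spread}
Let $U$ be a multiset of $m$ vertices in which every vertex occurs fewer than $m/2$ times, and put $J=6\lceil\log m\rceil$. In polynomial time one can compute $h\colon V(G)\to[0,1]$ such that
\begin{enumerate}[label=(\alph*)]
\item $h=0$ on at least $m/16$ members of $U$, and $h=1$ on at least $m/16$ members of $U$;
\item the variation of $h$ along any path of a $\Lambda$-taut track is at most $30\Lambda J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $v\in U$ and $r$, with $r$ as small as possible, such that at least $m/2$ members $u$ satisfy $d(v,u)\le r$ and $d(u,v)\le r$. Call these members \emph{central}. One of them is a vertex other than $v$, so $r>0$ and $g\le2r$. Put $\delta=r/(2J)$.

Consider the out-ball and the in-ball of radius $r/2$ around any $u\in U$. By the choice of $r$, their intersection contains fewer than $m/2$ members. So one of the two balls contains fewer than $3m/4$ members. Call its direction the \emph{light} direction of $u$.

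We now remove members until none remain. Pick a remaining member $u$, and let $n_j$ be the number of remaining members within distance $j\delta$ of $u$ in its light direction. We have $n_0\ge1$, $n_J\le m$ and $(8/7)^J>m$. Hence $n_{j+1}\le\frac87n_j$ for some $j<J$. The $n_j$ members within distance $j\delta$ form a \emph{cluster}. We remove them, and discard the other remaining members within distance $(j+1)\delta$. Each cluster has fewer than $3m/4$ members, and at least $7m/8$ members end up in clusters.

By the triangle inequality, the distance from a cluster grown outwards to any later cluster exceeds $\delta$. Likewise, the distance to a cluster grown inwards from any later cluster exceeds $\delta$. List the outward clusters in order of creation, followed by the inward clusters in reverse order of creation. Then the distance from any cluster to any cluster further along the list exceeds $\delta$.

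Let $U_1$ be the union of the shortest prefix of the list with at least $m/16$ members, and let $U_2$ be the union of the other clusters. Then $|U_1|<13m/16$, and so $|U_2|>m/16$. At least $3m/8$ central members are clustered, so one of $U_1,U_2$ contains at least $3m/16$ of them. Define
\[
f_1(u)=\frac{d(v,u)}{r}-1,\qquad f_2(u)=\frac{d(u,v)}{r}-1,\qquad
f_3(u)=\begin{cases}d(U_1,u)/\delta&\text{if this set is }U_1,\\ d(u,U_2)/\delta&\text{otherwise.}\end{cases}
\]
Let $h_j$ be $f_j$ truncated to $[0,1]$, and let $h=\max(h_1,h_2,h_3)$. Then $h=0$ on the central members of the chosen set, and $h=1$ on all of the other set. This proves~(a).

For~(b), take a path of a $\Lambda$-taut track. If $h=1$ along all of it, there is nothing to prove. Otherwise let $x$ and $y$ be its first and last nodes with $h<1$. The arcs outside the $x$-to-$y$ subpath contribute at most $2$. We have $d(\bar x,v)<2r$ and $d(v,\bar y)<2r$. By~\eqref{eq:taut}, the subpath projects to a walk of length at most $\Lambda(4r+g)\le6\Lambda r$.

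Along an edge $e$, the function $h_1$ rises by at most $\len(e)/r$, and $h_2$ falls by at most $\len(e)/r$. The function $h_3$ rises (in the first case) or falls (in the second case) by at most $\len(e)/\delta$. A sequence in $[0,1]$ whose total rise, or total fall, is at most $a$ has variation at most $2a+1$. The variation of a maximum is at most the sum of the variations. As $J\ge6$, the variation of $h$ is at most
\[
2+2(12\Lambda+1)+(24\Lambda J+1)\le30\Lambda J.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:good}
There is an integer $\theta=O(K\log K)$, with $\theta\ge 2K$, such that a good marking of any frame with more than $\theta$ segments can be computed in polynomial time.
\end{lemma}
\begin{proof}
Choose $\theta\ge2K$ so that $480K\cdot6\lceil\log m\rceil<m/32$ for all $m>2\theta$. Let $U$ be the multiset of locations of the $m=2|\Sigma|$ ends. A vertex occurs in $U$ at most $2K<m/2$ times, so Lemma~\ref{lem:spread} gives a function $h$. Among the $32$ open intervals $(j/32,(j+1)/32)$ with $0\le j<32$, pick one that contains the $h$-values of at most $m/32$ ends. Mark an end left if its value is at most $j/32$, and right otherwise. By~(a), $\mu(\lambda)\ge m/16$.

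Fix any configuration. Draw $\tau$ uniformly from the chosen interval, and let $X$ consist of its nodes $x$ with $h(\bar x)<\tau$. This set is closed, because membership depends only on location. It contains all left ends and at most $m/32$ right ends. An arc $xy$ has exactly one endpoint in $X$ with probability at most $32|h(\bar x)-h(\bar y)|$. The arcs of the configuration lie on $k$ paths, one in each track. By~(b), the expected number of arcs with exactly one endpoint in $X$ is at most $32\cdot k\cdot30\Lambda J=480KJ<m/32$. Hence some $\tau$ gives $c(X)<m/16\le\mu(\lambda)$.
\end{proof}

\paragraph{The algorithm.}
The \emph{volume} of a frame is the number of nodes $x$ such that $a\preceq x\preceq b$ for one of its segments $(a,b)$. We set $Z(\emptyset)=1$ and process all nonempty frames with at most $\theta+K$ segments in order of increasing volume. For each such frame $\Sigma$ we do the following.
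\begin{enumerate}
\item Compute $S(\Sigma,\lambda)$ for every marking $\lambda$, using~\eqref{eq:S}.
\item If $|\Sigma|\le\theta$, compute $Z(\Sigma)$ using~\eqref{eq:peel}. Otherwise find a good marking $\lambda$ by Lemma~\ref{lem:good} and set $Z(\Sigma)=S(\Sigma,\lambda)$.
\item Compute $A(\Sigma,\lambda)$ and $B(\Sigma,\lambda)$ for every marking $\lambda$, using~\eqref{eq:AB}.
\end{enumerate}

\paragraph{Correctness.}
The identities were proved above, so we only have to check that their right-hand sides are available. Equation~\eqref{eq:S} does not increase the number of segments. Equation~\eqref{eq:peel} increases it by at most $K$, and is used only when $|\Sigma|\le\theta$. Moreover, if one side of a split is nonempty, then the other side has smaller volume than $\Sigma$: all its nodes are counted for $\Sigma$, and it loses the endpoints of the segments of the first side. So every frame that we refer to has already been processed. The frame that defines $Z^*$ has $k\le\theta$ segments, so it is processed too.

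There are at most $(N^2+1)^{\theta+K}$ frames, each with at most $4^{\theta+K}$ markings. The splits that we need can be listed by trying all pairs of these frames. This proves the following.

\begin{theorem}\label{thm:count}
For $k$ tracks that are $\Lambda$-taut and have $N$ nodes in total, the sum~\eqref{eq:goal} can be computed with $N^{O(K\log K)}$ ring additions, subtractions and multiplications, and $N^{O(K\log K)}n^{O(1)}$ further time, where $K=2\Lambda k$.
\end{theorem}

\section{Packing Short Directed Cycles}\label{sec:cycles}
In this section the lengths belong to $\{1,\dots,W\}$. If $\OPT$ were within a constant factor of the girth, then every walk of length at most $\OPT$ would satisfy~\eqref{eq:taut} with a constant $\Lambda$. In general the girth is much smaller. We fix this by charging for vertices, so that all cycles become expensive while the total charge stays bounded. Throughout, put
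\[
M=k^2F\qquad\text{and}\qquad T=M(M+1).
\]

\paragraph{Rounding fractional packings.}
A \emph{fractional packing} gives each cycle $C$ a mass $x_C\ge0$, such that the cycles through any one vertex have total mass at most $1$. Theorem~\ref{thm:rrst} turns a fractional packing of large mass into $k$ disjoint cycles, but says nothing about their lengths. We apply it to a subgraph whose total length is small.

\begin{lemma}\label{lem:round}
Let $\ell>0$. If $G$ has a fractional packing of total mass at least $T$ that uses only cycles of length at most $\ell$, then $\OPT\le3F^2\ell$.
\end{lemma}
\begin{proof}
Consider only cycles of positive mass. If $k$ of them are disjoint, then $\OPT\le k\ell$ and we are done. Assume otherwise. A maximal disjoint subfamily has fewer than $k$ members and meets every one of our cycles. So one of its members, $C_0$, meets cycles of total mass at least $T/k=kF(M+1)$. For each cycle that meets $C_0$, fix one common vertex and call it the \emph{base} of that cycle. The mass based at any one vertex is at most $1$.

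Walk along $C_0$ from an arbitrary vertex, and close off an \emph{interval} each time the mass based in the current interval reaches $M$. Each interval carries mass less than $M+1$, so we can form $kF$ consecutive, vertex-disjoint intervals. Scale the masses down so that each carries exactly $M$. Divide the intervals into $F$ groups of $k$ consecutive intervals. The \emph{span} of a group is the subpath of $C_0$ formed by its intervals. The $F$ spans are vertex-disjoint.

Fix a group, with intervals $I_1,\dots,I_k$ in their order along the span. Independently for each $j$, draw a cycle $C_j$ based in $I_j$, choosing $C$ with probability $x_C/M$. These $k$ cycles are never pairwise disjoint. Hence there are $a<b$ such that $C_a$ and $C_b$ intersect with probability at least $1/k^2$.

We build a flow from $I_b$ back to $I_a$. If $C$ is based in $I_a$, $C'$ is based in $I_b$, and they intersect, then $C\cup C'$ contains a path from the base of $C'$ to the base of $C$. Its length is at most $2\ell$. Send $M\cdot\Pr[C_a=C,\ C_b=C']$ units along this path. The total value is at least $M/k^2=F$. The amount of flow that uses a vertex $v$ is at most
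\[
M\Pr[v\in C_a]+M\Pr[v\in C_b]\le1,
\]
because the left-hand side is the mass of the cycles through $v$ that are based in $I_a\cup I_b$. After scaling, we have a flow of value exactly $F$ that respects unit vertex capacities and costs at most $2F\ell$. By the integrality of minimum-cost flows, there are $F$ vertex-disjoint paths from $I_b$ to $I_a$ of total length at most $2F\ell$.

Let $H$ be the union of $C_0$ and of these paths, over all $F$ groups. The edges of $H$ have total length at most $\ell+2F^2\ell\le3F^2\ell$. Let $Y$ be any set of fewer than $F$ vertices. It misses the span of some group, and it misses one of the $F$ paths of that group. This path leads from a later vertex of the span to an earlier one. Together with the part of the span between them, it forms a closed walk that avoids $Y$. So $Y$ does not meet all cycles of $H$. By Theorem~\ref{thm:rrst}, $H$ contains $k$ disjoint cycles, and their total length is at most that of $H$.
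\end{proof}

\paragraph{The tolls.}
Let $\Lambda=4kF^2+T+1=O(k^4F^2)$.

\begin{lemma}\label{lem:toll}
Given an integer $Q$ with $1\le Q\le k\cdot\OPT$, one can compute in polynomial time positive integer \emph{tolls} on the edges such that every cycle has toll at least $n$, and every packing of total length at most $Q$ has total toll at most $\Lambda n$.
\end{lemma}
\begin{proof}
Put $\ell=Q/(4kF^2)$, so that $3F^2\ell<\OPT$. By Lemma~\ref{lem:round}, every fractional packing of cycles of length at most $\ell$ has mass less than $T$. By duality, there are values $y(v)\ge0$ of sum at most $T$ that add up to at least $1$ on each such cycle. Hence the system
\[
y\ge0,\qquad \sum_{v}y(v)\le T,\qquad \frac{\len(C)}{\ell}+\sum_{v\in C}y(v)\ge1\quad\text{for every cycle }C
\]
is feasible. Separating over the cycle constraints is a shortest cycle computation with nonnegative lengths, so we can find a solution in polynomial time. Give the edge $uv$ the toll
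\[
p(uv)=\bigl\lceil n\,(\len(uv)/\ell+y(v))\bigr\rceil .
\]
Every cycle has toll at least $n$. A packing enters each vertex at most once and has at most $n$ edges. If its length is at most $Q$, then its toll is at most $n(Q/\ell+T)+n=\Lambda n$.
\end{proof}

\paragraph{Counting within a budget.}
Given $Q\le k\cdot\OPT$, we count the packings of total length at most $Q$ according to the lengths of their cycles. Number the vertices, call the smallest vertex of a cycle its \emph{root}, and order the cycles $C_1,\dots,C_k$ of a packing by their roots. We compute
\[
\Phi_Q=\sum_{\text{packings of total length at most }Q} z_1^{\len(C_1)}\cdots z_k^{\len(C_k)}.
\]
We work in the ring of polynomials in $z_1,\dots,z_k$ in which terms of total degree above $Q$ are dropped and coefficients are taken modulo $n^n+1$. A packing is determined by the successor, if any, of each vertex. So there are at most $n^n$ packings, and the modulus loses no information.

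Compute the tolls of Lemma~\ref{lem:toll}. Enumerate all choices of roots $r_1<\dots<r_k$, edges $u_ir_i$, and integers $j_i\in[0,\Lambda n]$, where $u_i>r_i$. For each choice, define the track $D_i$ as follows.
\begin{enumerate}[label=(\roman*)]
\item Its nodes are the pairs $(v,j)$ with $v\ge r_i$ and $0\le j\le\Lambda n$. The location of $(v,j)$ is $v$.
\item For every edge $uv$ it has an arc from $(u,j)$ to $(v,j+p(uv))$, whenever both are nodes. The weight of this arc is $z_i^{\len(uv)}$.
\item Its terminals are $s_i=(r_i,0)$ and $t_i=(u_i,j_i)$.
\end{enumerate}
Apply Theorem~\ref{thm:count} to $G$ \emph{with the tolls as edge lengths}, with $g=n$, $\varphi(1)=1$, and $\varphi(q)=0$ for $q\ge2$. Multiply the result by $\prod_i z_i^{\len(u_ir_i)}$, and add up over all choices.

\paragraph{Correctness.}
The tolls are positive, so the tracks are acyclic. Every cycle has toll at least $g$, and every path of a track projects to a walk of toll at most $\Lambda g$. Hence the tracks are $\Lambda$-taut and the theorem applies.

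The $s_i$-to-$t_i$ paths of $D_i$ correspond bijectively to the $r_i$-to-$u_i$ walks of toll $j_i$ that use no vertex smaller than $r_i$. Our choice of $\varphi$ keeps exactly the tuples in which these walks are disjoint simple paths. Adding the edges $u_ir_i$ turns such a tuple into a packing with roots $r_1,\dots,r_k$, and the term that we add is the monomial of this packing. A packing determines all the $r_i$, $u_i$ and $j_i$, so it arises at most once. If its length is at most $Q$, then its toll is at most $\Lambda n$, so it does arise. Longer packings contribute zero in our ring. The result is therefore $\Phi_Q$.

\paragraph{Finding an optimal packing.}
We compute $\Phi_Q$ for $Q=1,2,\dots,nW$, and stop at the first nonzero polynomial. Every budget that we try is at most $\OPT$, as Lemma~\ref{lem:toll} permits. If we never stop, there is no packing. Otherwise we stop at $Q=\OPT$, and the sum of the coefficients is the number of optimal packings. To find one, go through the edges and delete each edge whose removal leaves the optimum unchanged. The edges that remain form an optimal packing.

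There are $n^{O(k)}$ choices in the enumeration. The tracks have $O(n^2)$ nodes, and $K=O(k^5F^2)$. For the min-sum objective we may set $z_1=\dots=z_k$, so a ring operation takes $(nW)^{O(1)}$ time. This gives our main result.

\begin{theorem}\label{thm:cycles}
Fix $k\ge2$. Given an $n$-vertex directed graph with edge lengths in $\{1,\dots,W\}$, one can find $k$ vertex-disjoint cycles of minimum total length, or report that no $k$ disjoint cycles exist, in deterministic $n^{O(k^5F^2\log F)}W^{O(1)}$ time. The number of optimal solutions can be computed in the same time.
\end{theorem}

\begin{remark}
The edge-disjoint problem reduces to the vertex-disjoint one in the line graph, where the step from an edge $e$ to the next edge has length $\len(e)$. Disjoint cycles there are edge-disjoint closed trails of $G$. In a min-sum solution each trail is a cycle, since otherwise it would contain a shorter one.
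\end{remark}

\paragraph{Extension to the min-max objective.}
No cycle of a min-sum packing is longer than $\OPT$. So a packing whose longest cycle is as short as possible has total length at most $k\cdot\OPT$. After finding $\OPT$, we compute $\Phi_Q$ for $Q=k\cdot\OPT$, this time with $k$ separate variables. Its monomials reveal the min-max optimum and the number of packings that attain it. One such packing is again found by deleting edges. A ring operation now takes $(nW)^{O(k)}$ time.

\paragraph{Extension to large lengths.}
Let the lengths be arbitrary, fix either objective, and let $0<\epsilon\le1$. Try each edge length $b$ as the length of the longest edge in an optimal packing. Delete all longer edges, and round the other lengths up to multiples of $\epsilon b/n$. In these units the lengths lie in $\{1,\dots,\lceil n/\epsilon\rceil\}$, so we can solve the rounded instance exactly. For the correct $b$, rounding raises the objective of any packing by at most $\epsilon b$, and $b$ is at most the optimum. We return the best packing found, measured by the original lengths.

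\begin{theorem}\label{thm:ext}
Fix $k\ge2$. For lengths in $\{1,\dots,W\}$, one can find and count the packings that minimize the length of the longest cycle in $n^{O(k^5F^2\log F)}W^{O(k)}$ time. For arbitrary positive lengths, both the min-sum and the min-max problem have a fully polynomial-time approximation scheme.
\end{theorem}

\begin{remark}
With lengths written in binary, the min-max problem is NP-hard for $k=2$. Given positive integers $a_1,\dots,a_q$ with $q\ge3$, arrange $q$ layers of two vertices in a ring, with all edges from each layer to the next. Edges entering one vertex of layer $j$ have length $1$, and edges entering the other have length $1+a_j$. Two disjoint cycles must each take one vertex of every layer, and any such choice is possible. Minimizing the longer cycle therefore solves \textsc{Partition}.
\end{remark}

\section{Counting Disjoint Shortest Paths}\label{sec:dsp}
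The previous section used the term $g$ in~\eqref{eq:taut}. Here we use the distance term instead. The lengths are arbitrary positive numbers, and we are given terminal pairs $(s_1,t_1),\dots,(s_k,t_k)$ with each $t_i$ reachable from $s_i$. An undirected graph is handled by replacing each edge with two opposite edges.

\paragraph{The tracks.}
Let $D_i$ contain a copy of every vertex reachable from $s_i$, and an arc of weight $1$ for every edge $uv$ between such vertices with $d(s_i,u)+\len(uv)=d(s_i,v)$. This graph is acyclic, and each of its paths is a shortest path in $G$. It is therefore a $1$-taut track for $g=0$. Its $s_i$-to-$t_i$ paths are exactly the shortest $s_i$-to-$t_i$ paths of $G$. We have $N\le kn$ and $K=2k$.

\paragraph{The count.}
Take $\varphi(1)=1$ and $\varphi(q)=z$ for $q\ge2$, where $z$ is a variable. The coefficient of $z^j$ in~\eqref{eq:goal} is then the number of tuples of shortest paths in which exactly $j$ vertices lie on more than one path. A shortest path from $s_i$ is determined by its vertex set, so there are at most $2^{kn}$ tuples. We may therefore compute modulo $2^{kn}+1$ and modulo $z^{n+1}$, and each ring operation takes polynomial time. The edge lengths do not enter the ring, so their size does not matter.

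The constant term counts the disjoint tuples, and the least $j$ with a nonzero coefficient is the minimum number of shared vertices. To find a tuple that attains it, go through the arcs of the tracks and delete each arc whose removal keeps this coefficient nonzero. The remaining arcs form such a tuple.

\begin{theorem}\label{thm:dsp}
Given an $n$-vertex directed or undirected graph with positive edge lengths and $k\ge2$ terminal pairs, one can count the $k$-tuples of vertex-disjoint shortest $s_i$-to-$t_i$ paths in deterministic $n^{O(k\log k)}$ time. In the same time one can find shortest $s_i$-to-$t_i$ paths that minimize the number of vertices lying on more than one of them, and count the optimal tuples.
\end{theorem}

\begin{remark}
To minimize $\sum_{i<j}|V(P_i)\cap V(P_j)|$ instead, take $\varphi(q)=z^{q(q-1)/2}$ and keep the powers of $z$ up to $k^2n$.
\end{remark}

\end{document}
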